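# On the decay of time correlations in the crystal phase of the three-dimensional plaquette model

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a low temperature phase of a short range spin system without disorder, time correlations are generally expected to decay at least as fast as a stretched exponential. The three-dimensional plaquette Ising model has long been studied as a lattice glass, and simulations indicate that its droplets meet energy barriers that grow with their size. We prove that in its crystal phase, where spatial correlations decay exponentially, the equilibrium autocorrelations of Glauber dynamics decay as a power of time. The exponent is $6+O(1/\beta)$ at inverse temperature $\beta$. We also show that a thermalized cubic droplet of side $L$ lives for a time $e^{(2\beta+O(1))L}$, and that mixing from a warm start in a box of side $n$ takes time $n^{1/2+O(1/\beta)}$.

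## 1. Introduction

Let $X(t)$ be a Glauber dynamics for a finite range, translation invariant spin system on $\mathbb Z^d$, and let $T_t$ be its semigroup. Suppose that $X(0)$ is distributed according to a Gibbs measure $\mu$. For a local function $f$, define
$$
C_f(t)\doteq \operatorname{Cov}\big(f(X(0)),f(X(t))\big)=\operatorname{Var}_\mu(T_{t/2}f). \tag{1.1}
$$
Under strong spatial mixing, $C_f$ decays exponentially [17]. In a pure phase at low temperature the decay is instead governed by rare droplets of other phases.

For the Ising model, Huse and Fisher [12] predicted decay like $e^{-c\sqrt t}$ when $d=2$ and exponential decay when $d\ge3$. In their theory a power law appears when the couplings are random. Bodineau and Martinelli [3] proved the lower bound for $d=2$, and Ganguly and Gheissari [10] recently proved polynomial mixing with plus boundary conditions in that case. The predictions for the pure model rest on a droplet of diameter $L$ disappearing in a time of order $L^2$.

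There is a simple model for which this premise is believed to fail. A *plaquette* is the set of four vertices of a unit square of $\mathbb Z^3$. Write the spins as $\sigma_x=(-1)^{\omega_x}$ with $\omega_x\in\{0,1\}$. A plaquette is *frustrated* if the product of its spins is $-1$. Let $s(\omega)$ be the set of frustrated plaquettes, and set
$$
E(\omega)\doteq|s(\omega)|. \tag{1.2}
$$
This is the energy of the plaquette, or four-spin gonihedric, Ising model [20]. The Gibbs measure obtained from plus boundary conditions at low temperature is called the crystal phase.

Consider a cube of minus spins of side $L$ in a sea of plus spins. Its faces cost nothing and its edges cost $12L$. Removing one row of spins along an edge raises the energy by about $2L$. Following an argument of Shore, Holzer and Sethna [21] for a related model, Lipowski and Johnston [14] attributed the glassy behavior of the plaquette model to such barriers. On the basis of simulations, they and Espriu [15] suggested that the time to invert the cube grows exponentially in $L$ at a fixed positive temperature. Lipowski [13] later argued that droplets with energy of order $L$ could explain the stretched exponential correlations seen in the supercooled liquid.

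Apply the reasoning of [12] to these cubes in the crystal. A cube has probability about $e^{-12\beta L}$ and lifetime about $e^{2\beta L}$. The cubes that survive until time $t$ should therefore contribute $t^{-6}$ to (1.1).

This calculation leaves two questions. The first is whether the barrier survives when $\beta$ is fixed and $L\to\infty$, so that the cube is covered by thermal defects. The second is whether an excitation of another shape is slower for the same energy. We answer both at low temperature, and obtain matching bounds on the exponent as $\beta\to\infty$. We know of no earlier proof of power law relaxation in a translation invariant phase with exponentially decaying correlations, for a finite range translation invariant Glauber dynamics with positive rates.

The contour description we use is of a familiar kind; see [11] for the algebraic method and [19] for gonihedric models. The birth and death process for contours comes from [8], and it is compared with single spin updates in [6]. The resulting estimate is a form of weak Poincaré inequality, as in the recent low temperature work [9]. The new ingredients are two sharp bounds on energy barriers, Lemmas 4.1 and 5.1, and an estimate for the effect of the large contours that loses no factor of the volume, Lemma 4.4.

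Finally, Bergamaschi, Gheissari and Liu [2] prove mixing within a phase in polylogarithmic time for a block dynamics, for codes whose connected clusters of defects can be erased locally. They ask whether single site updates do as well. The plaquette model has this erasure property, and we show that from warm starts its single site dynamics needs polynomial time. Their question concerns a start from a ground state, which we do not treat. Rigorous results on other plaquette models can be found in [1] and its references.

Section 2 lists the assumptions, and Section 3 constructs the crystal phase and states the main results. Sections 4 and 5 prove the upper and lower bounds. Section 6 treats mixing within the phase. Two standard estimates for contour gases are proved in the Appendix.

## 2. Assumptions

We identify a configuration $\omega$ with the set $\{x:\omega_x=1\}$, and add configurations modulo 2. Thus $s(\omega+\omega')$ is the symmetric difference of $s(\omega)$ and $s(\omega')$. Let $\omega^x\doteq\omega+\{x\}$ and $\nabla_xg(\omega)\doteq g(\omega^x)-g(\omega)$. The generator of $X$ is
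$$
\mathcal Lg(\omega)\doteq\sum_x c_x(\omega)\nabla_xg(\omega).
$$

**Condition 2.1.** *The rates $c_x$ are strictly positive, have finite range, and are covariant under translations and permutations of the coordinates. They satisfy*
$$
c_x(\omega)=e^{-\beta[E(\omega^x)-E(\omega)]}\,c_x(\omega^x).
$$

**Remark 2.2.** The energy difference involves only the 12 plaquettes that contain $x$. The Metropolis and heat bath rates satisfy the condition.

**Condition 2.3.** $\beta\ge1000$.

We make no attempt to optimize numerical constants. The letter $M$ denotes a finite constant that may change from line to line. It may depend on $\beta$, the rates and the observable, but never on time, length or volume parameters. Distances are in the supremum norm.

For a finite box $\Lambda$, let $\mu_\Lambda$ be the probability measure on configurations $\omega\subset\Lambda$ that is proportional to $e^{-\beta E(\omega)}$. Let $T^\Lambda_t$ be the semigroup in which only sites of $\Lambda$ are updated. It is reversible under $\mu_\Lambda$, with Dirichlet form
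$$
\mathcal E_\Lambda(g)\doteq\frac12\sum_{x\in\Lambda}\mu_\Lambda\big[c_x(\nabla_xg)^2\big].
$$

## 3. A power law for the time correlations

### 3.1. Definition of the crystal phase

By a *plane* we mean a set $\{x:x_i=m\}$. Let $E_P(u)$ be the number of frustrated plaquettes of $u$ that lie in the plane $P$, so that $E(u)=\sum_PE_P(u)$. Define $\partial_iu(x)\doteq u(x+e_i)+u(x)$.

**Lemma 3.1.** *Let $u$ be a finite configuration.*

(a) *$E_P(u)$ is even. If $P$ meets $u$ then $E_P(u)\ge4$, with equality only if $u\cap P$ is a rectangle. The frustrated plaquettes in $P$ determine $u\cap P$.*

(b) *At most $E(u)/4$ planes meet $u$. For some $i$, at most $E(u)/12$ planes normal to $e_i$ meet $u$.*

*Proof.* In a plane normal to $e_3$, the frustrated plaquettes are given by $\partial_1\partial_2u$. This linear map is injective on finite configurations, as one sees from the lexicographically largest point. Each row and each column contains an even number of frustrated plaquettes. Hence a nonempty set of them has at least four elements. A set with exactly four has the form $\{a,b\}\times\{c,d\}$, which is the image of a rectangle. This proves (a), and (b) follows by summing over planes. ∎

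Two distinct plaquettes are *adjacent* if they are faces of a common unit cube. Each plaquette has 10 neighbors, so at most $100^k$ connected sets of size $k$ contain a given plaquette. Two sets of plaquettes are *incompatible*, written $\gamma\nsim\gamma'$, if they intersect or contain adjacent plaquettes.

**Lemma 3.2.** *Let $\Lambda$ be a box, let $\omega\subset\Lambda$, and let $\gamma$ be a connected component of $s(\omega)$. There is a unique finite $u_\gamma$ with $s(u_\gamma)=\gamma$. It is contained in $\Lambda$, and its diameter is less than $|\gamma|$.*

*Proof.* Describe a set of plaquettes by functions $(s_1,s_2,s_3)$, where $s_i(x)$ indicates the plaquette normal to $e_i$ with lowest corner $x$. For $s(\omega)$ we have $s_1=\partial_2\partial_3\omega$, and similarly for $s_2$ and $s_3$. Hence
$$
\partial_1s_1=\partial_2s_2=\partial_3s_3. \tag{3.1}
$$
At each point, (3.1) involves only the faces of one unit cube. It therefore also holds for $\gamma$.

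Finite configurations form the ring of Laurent polynomials in three variables over $\mathbb F_2$. This ring has unique factorization, and the $\partial_i$ act as multiplication by three nonassociate primes. The common value in (3.1) for $\gamma$ is thus $\partial_1\partial_2\partial_3u_\gamma$ for a unique $u_\gamma$. Cancellation gives $s(u_\gamma)=\gamma$.

By Lemma 3.1, every plane that meets $u_\gamma$ contains a plaquette of $\gamma$, and so meets $\omega$. This gives $u_\gamma\subset\Lambda$. Since $\gamma$ is connected, two such parallel planes are less than $|\gamma|$ apart. ∎

A *contour* is a nonempty connected set of the form $s(u)$ with $u$ finite. Every contour satisfies $|\gamma|\ge12$ and $|u_\gamma|\le|\gamma|^3$. There are at most $3\cdot100^k$ contours of size $k$ up to translation. It follows that
$$
\#\{\gamma:|\gamma|=k,\ x\in u_\gamma\}\le e^{6k},\qquad
\#\{\gamma':|\gamma'|=k,\ \gamma'\nsim\gamma\}\le|\gamma|e^{6k}. \tag{3.2}
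$$
With $w_\gamma\doteq e^{-\beta|\gamma|}$, Condition 2.3 gives
$$
\sum_{\gamma:\,x\in u_\gamma}|\gamma|^2e^{2|\gamma|}w_\gamma\le\frac12,\qquad
\sum_{\gamma'\nsim\gamma}|\gamma'|^2e^{2|\gamma'|}w_{\gamma'}\le\frac{|\gamma|}2. \tag{3.3}
$$

For a finite collection $\mathcal D$ of contours, let $\pi_{\mathcal D}$ be the law on pairwise compatible families $\Gamma\subset\mathcal D$ that is proportional to $\prod_{\gamma\in\Gamma}w_\gamma$. By Lemma 3.2, the contours of $\omega$ under $\mu_\Lambda$ have this law with $\mathcal D=\{\gamma:u_\gamma\subset\Lambda\}$, and $\omega=\sum_{\gamma\in\Gamma}u_\gamma$. If we condition on the presence or absence of some contours, the remaining ones again have a law of this form.

For a nonnegative function $b$ on contours, define
$$
(\mathsf Ab)_\gamma\doteq\sum_{\gamma'\nsim\gamma}w_{\gamma'}b_{\gamma'}.
$$
The next two lemmas are proved in the Appendix.

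**Lemma 3.3.** *The following hold for every finite $\mathcal D$.*

(a) *For distinct contours, $\pi_{\mathcal D}(\gamma_1,\dots,\gamma_m\in\Gamma)\le\prod_jw_{\gamma_j}$. For $\gamma\in\mathcal D$, $\pi_{\mathcal D}(\gamma\in\Gamma)\ge e^{-(\beta+1)|\gamma|}$.*

(b) *For every $g$,*
$$
\operatorname{Var}_{\pi_{\mathcal D}}(g)\le2\sum_{\gamma\in\mathcal D}\pi_{\mathcal D}\big[1_{\{\gamma\in\Gamma\}}\big(g(\Gamma)-g(\Gamma\setminus\{\gamma\})\big)^2\big].
$$

(c) *Suppose that adding $\gamma$ to a compatible family changes $F$ by at most $d_\gamma$, and that $b\ge d+\mathsf Ab$. Then $|\pi_{\mathcal D}F-\pi_{\mathcal D\setminus\{\gamma\}}F|\le w_\gamma b_\gamma$. If the indicators $1_{\{\gamma\in\Gamma\}}$ are revealed in a fixed order, the martingale differences $\Delta_\gamma$ of $F$ have conditional moments*
$$
\pi_{\mathcal D}\big[|\Delta_\gamma|^r\mid\text{past}\big]\le w_\gamma b_\gamma^r,\qquad r\ge2.
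$$

**Lemma 3.4.** *As $\Lambda\uparrow\mathbb Z^3$, the measures $\mu_\Lambda$ converge to a Gibbs measure $\mu$ that is invariant under translations and coordinate permutations. If $F$ and $G$ are bounded by $1$ and depend on finite sets $B$ and $B'$, then*
$$
|\mu F-\mu_\Lambda F|\le2\sum_{y\notin\Lambda}e^{-\operatorname{dist}(y,B)},\qquad
|\operatorname{Cov}_\mu(F,G)|\le8\sum_ye^{-\operatorname{dist}(y,B)-\operatorname{dist}(y,B')}. \tag{3.4}
$$

The measure $\mu$ is the crystal phase. By (3.2) and Lemma 3.3(a), $\mu(\sigma_0)\ge0.99$, and each plaquette is frustrated with probability at most $0.01$.

### 3.2. Statement of the results

Let $C_0\doteq1300$. Conditions 2.1 and 2.3 are in force from now on.

**Theorem 3.5.** *For every local function $f$ and all $t\ge1$,*
$$
C_f(t)\le M\,t^{-6+C_0/\beta}. \tag{3.5}
$$
*If $f$ is a single spin, or the indicator that a given plaquette is frustrated, then also*
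$$
C_f(t)\ge M^{-1}t^{-6-C_0/\beta}. \tag{3.6}
$$

Let $Q\doteq\{1,\dots,L\}^3$ and $m_Q\doteq L^{-3}\sum_{x\in Q}\sigma_x$. Let $\mu^Q$ be the law of $\omega+Q$ when $\omega$ has law $\mu$. In words, we take a sample of the crystal and invert all the spins in $Q$.

**Theorem 3.6.** *Let $X(0)$ have law $\mu^Q$. Then*
$$
\begin{aligned}
\mathbb P\big(m_Q(X(t))\le-\tfrac23\big)&\ge1-Me^{-L}&&\text{for }t\le e^{(2\beta-C_0)L},\\
\big|\mathbb E\,m_Q(X(t))-\mu(\sigma_0)\big|&\le Me^{-L}&&\text{for }t\ge e^{(2\beta+C_0)L}.
\end{aligned}
$$

**Corollary 3.7.** (a) *The spectral gap of the dynamics in $Q$ with plus boundary conditions is at most $Me^{-(2\beta-C_0)L}$.*

(b) *In equilibrium, large deviations of occupation times are only polynomially unlikely:*
$$
\mathbb P_\mu\Big(\frac1t\int_0^t\sigma_0(X(s))\,ds\le0\Big)\ge M^{-1}t^{-6-C_0/\beta},\qquad t\ge1.
$$

We use two standard results. The first is Burkholder's form of Rosenthal's inequality [4, Theorem 21.1].

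**Theorem 3.8.** *For each $p\ge2$ there is $C_p<\infty$ such that, for any martingale differences $\Delta_j$,*
$$
\mathbb E\Big|\sum_j\Delta_j\Big|^p\le C_p\,\mathbb E\Big(\sum_j\mathbb E[\Delta_j^2\mid\mathcal F_{j-1}]\Big)^{p/2}+C_p\sum_j\mathbb E|\Delta_j|^p.
$$

The second is the finite speed of propagation; see [17, Section 3] and [16, Chapter I]. Let $f_x$ be the translate of $f$ by $x$, and let $B_r(x)$ be the ball of radius $r$ about $x$.

**Lemma 3.9.** *For each local $f$ there is $M$ such that, if $t\ge1$, $r\ge Mt$ and $B_r(x)\subset\Lambda\subset\mathbb Z^3$, then*
$$
\big\|T^\Lambda_tf_x-T_t^{B_r(x)}f_x\big\|_\infty\le Me^{-r}.
$$

In particular, expectations of local functions at a fixed time are limits of their finite volume counterparts.

## 4. Proof of the upper bound

Fix a box $\Lambda$ and an integer $\ell\ge0$. Call a contour *small* if its size is at most $\ell$, and *large* otherwise. Let $\Pi$ be conditional expectation under $\mu_\Lambda$ given the family of large contours. In this section norms are taken with respect to $\mu_\Lambda$. We estimate separately the two terms in
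$$
\|g\|_2^2=\|g-\Pi g\|_2^2+\|\Pi g\|_2^2. \tag{4.1}
$$

### 4.1. The height of a barrier

The following lemma shows that no excitation has a larger ratio of barrier to energy than the cube, up to an additive constant. Lexicographic paths are a standard device [17]. What matters here is the coefficient $7/6$.

**Lemma 4.1.** *The sites of any finite configuration $u$ can be ordered as $z_1,\dots,z_m$ so that the configurations $u^j\doteq\{z_1,\dots,z_j\}$ satisfy*
$$
E(u^j)\le\tfrac76E(u)+4,\qquad0\le j\le m.
$$

*Proof.* We first consider a finite planar configuration with rows $r_b$, $b\in\mathbb Z$. For a row $r$, let $V(r)$ be the number of $a$ with $r(a)\ne r(a+1)$. The number of frustrated plaquettes is $\sum_bV(r_b+r_{b+1})$, and $V$ is subadditive. Hence deleting all rows above a given row $b_0$ does not increase this number.

After this deletion, write $r=r_{b_0}$ and $q=r_{b_0-1}$. Replace $r$ by $r'=r1_{\{a\le a_0\}}$. We compare $V(q+r')+V(r')$ with $V(q+r)+V(r)$, one pair $(a,a+1)$ at a time.

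- For $a<a_0$ the contributions agree.
- For $a>a_0$ the new contribution is the jump of $q$. It is at most the sum of the jumps of $q+r$ and $r$.
- For $a=a_0$ the new contribution is at most 2.

Thus restriction to a half plane does not increase the planar energy. Restriction to a half plane together with half of the next row increases it by at most 2.

By Lemma 3.1(b), we may label the axes so that at most $E(u)/12$ planes normal to $e_1$ meet $u$. Order the sites lexicographically by $(x_3,x_2,x_1)$. Then $u^j=u\cap D$, where $D$ is the set of sites up to and including $z=z_j$.

The intersection of $D$ with a plane is empty, the whole plane, a half plane, or a half plane with half of the next row. The last case occurs only for the planes normal to $e_1$, and for $\{x_2=z_2\}$ and $\{x_3=z_3\}$. Summing over the planes that meet $u$,
$$
E(u^j)\le E(u)+2\big(E(u)/12+2\big).\qquad∎
$$

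### 4.2. The small contours

**Lemma 4.2.** *For every $g$,*
$$
\|g-\Pi g\|_2^2\le K_\ell\,\mathcal E_\Lambda(g),\qquad\text{where }K_\ell\doteq Me^{(\beta/6+7)\ell}.
$$

*Proof.* Apply Lemma 3.3(b) conditionally on the large contours. This gives
$$
\|g-\Pi g\|_2^2\le2\sum_{|\gamma|\le\ell}\sum_\omega\mu_\Lambda(\omega)\,w_\gamma\big(g(\omega+u_\gamma)-g(\omega)\big)^2,
$$
where $u_\gamma\subset\Lambda$ and $\omega$ ranges over configurations whose contours are compatible with $\gamma$.

Join $\omega$ to $\omega+u_\gamma$ by the path $\omega+u^j_\gamma$ from Lemma 4.1. Since $E$ is subadditive, $E(\omega+u_\gamma^j)\le E(\omega)+\frac76|\gamma|+4$. Therefore
$$
\mu_\Lambda(\omega)\,w_\gamma\le e^{\beta(|\gamma|/6+4)}\mu_\Lambda(\omega+u^j_\gamma).
$$
The path has at most $|\gamma|^3$ steps, and for fixed $\gamma$ and $j$ the map $\omega\mapsto\omega+u_\gamma^j$ is injective. By the Cauchy–Schwarz inequality, the inner sum is at most
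$$
|\gamma|^3e^{\beta(|\gamma|/6+4)}\sum_{z\in u_\gamma}\mu_\Lambda\big[(\nabla_zg)^2\big].
$$
Sum over $\gamma$ using (3.2). Since the rates are bounded below, the lemma follows. ∎

### 4.3. The large contours

Bounding $\|\Pi g\|_2^2$ by the probability that $\Lambda$ contains a large contour would lose a factor $|\Lambda|$. To avoid this, we treat all translates of $f$ together. Let $\bar f_x\doteq f_x-\mu_\Lambda f_x$ and $p\doteq\beta/8$.

**Lemma 4.3.** *If $\sum_{x\in\Lambda}a_x^2\le1$, then $\big\|\sum_{x\in\Lambda}a_x\bar f_x\big\|_p\le M$.*

*Proof.* Let $f$ depend on the finite set $S$, and let $F=\sum_xa_xf_x$. Adding $\gamma$ changes $F$ by at most
$$
d_\gamma\doteq2\|f\|_\infty\sum_{x:\,(x+S)\cap u_\gamma\ne\emptyset}|a_x|.
$$
This sum has at most $|S||\gamma|^3$ terms. Define $\|d\|_*^2\doteq\sum_\gamma e^{-16|\gamma|}d_\gamma^2$. By the Cauchy–Schwarz inequality and (3.2),
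$$
\|d\|_*^2\le4\|f\|_\infty^2|S|^2\sum_kk^3e^{-10k}\le M.
$$

In the coordinates $e^{-8|\gamma|}d_\gamma$, the kernel of $\mathsf A$ is bounded by $e^{-8|\gamma|-8|\gamma'|}1_{\{\gamma\nsim\gamma'\}}$. This bound is symmetric, and by (3.2) its row sums are at most $1/2$. Hence $\mathsf A$ has norm at most $1/2$ for $\|\cdot\|_*$. The function $b\doteq\sum_{j\ge0}\mathsf A^jd$ thus satisfies $b=d+\mathsf Ab$ and $\|b\|_*\le M$.

Since $w_\gamma=e^{-8p|\gamma|}$ and $p\ge2$,
$$
\sum_\gamma w_\gamma b_\gamma^2\le\|b\|_*^2,\qquad
\sum_\gamma w_\gamma b_\gamma^p=\sum_\gamma\big(e^{-8|\gamma|}b_\gamma\big)^p\le\|b\|_*^p.
$$
Now apply Lemma 3.3(c) and Theorem 3.8. ∎

**Lemma 4.4.** *For all $t\ge0$,*
$$
\sum_{x\in\Lambda}\|\Pi T^\Lambda_t\bar f_x\|_2^2\le M\exp\big\{|\Lambda|e^{-(\beta-22)\ell}\big\}.
$$

*Proof.* Let $G$ be the event that the large contours form a specified family. The semigroup is a contraction on $L^p$. By Hölder's inequality and Lemma 4.3, for $\sum_xa_x^2\le1$,
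$$
\Big|\sum_xa_x\,\mu_\Lambda\big[T^\Lambda_t\bar f_x\mid G\big]\Big|\le M\mu_\Lambda(G)^{-1/p}.
$$
Take the supremum over $a$, square, and average over $G$. We obtain
$$
\sum_x\|\Pi T^\Lambda_t\bar f_x\|_2^2\le M\sum_G\mu_\Lambda(G)^{1-2/p}.
$$
Note that $w_\gamma^{1-2/p}=e^{-(\beta-16)|\gamma|}$. By Lemma 3.3(a) and (3.2), the last sum is at most
$$
\prod_{|\gamma|>\ell,\ u_\gamma\subset\Lambda}\big(1+e^{-(\beta-16)|\gamma|}\big)
\le\exp\Big\{|\Lambda|\sum_{k>\ell}e^{-(\beta-22)k}\Big\}.
$$
The geometric series is at most $e^{-(\beta-22)\ell}$. ∎

### 4.4. Combining the estimates

Given a large $t$, set
$$
\ell\doteq\Big\lfloor\frac{\log t}{\beta/6+8}\Big\rfloor,\qquad
n\doteq\big\lceil e^{(\beta-22)\ell/3}\big\rceil,
$$
and let $\Lambda$ be a cube of side $n$. Since $(\beta-22)/(\beta/6+8)\ge6-420/\beta$, we have
$$
|\Lambda|\ge M^{-1}t^{6-420/\beta},\qquad n\ge M^{-1}t^{3/2},\qquad
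t/K_\ell\ge M^{-1}t^{1/(\beta/6+8)}. \tag{4.2}
$$
Also $|\Lambda|e^{-(\beta-22)\ell}\le8$.

Let $v(s)\doteq\sum_{x\in\Lambda}\|T^\Lambda_s\bar f_x\|_2^2$. Then $v'(s)=-2\sum_x\mathcal E_\Lambda(T_s^\Lambda\bar f_x)$. By (4.1) and Lemmas 4.2 and 4.4,
$$
v(s)\le-\tfrac12K_\ell\,v'(s)+M.
$$
Since $v(0)\le M|\Lambda|$, it follows that
$$
\frac{v(t)}{|\Lambda|}\le Me^{-2t/K_\ell}+\frac M{|\Lambda|}\le Mt^{-6+420/\beta}. \tag{4.3}
$$

It remains to pass to infinite volume. Let $x$ be at distance at least $n/4$ from $\Lambda^c$, and let $r=\lfloor n/8\rfloor$. By (4.2), Lemma 3.9 applies when $t$ is large. It shows that $T_tf_x$ and $T^\Lambda_tf_x$ are both uniformly within $Me^{-r}$ of the local function $T_t^{B_r(x)}f_x$. Applying (3.4) to this function and to its square gives
$$
\big|C_f(2t)-\|T^\Lambda_t\bar f_x\|_2^2\big|\le Me^{-n/10}.
$$
Such sites make up a fixed positive fraction of $\Lambda$. Averaging over them and using (4.3),
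$$
C_f(2t)\le Mt^{-6+420/\beta}. \tag{4.4}
$$
Bounded values of $t$ are covered by increasing $M$. This proves (3.5).

## 5. Proof of the lower bound

Let $L\ge12$ and let $\Lambda$ be any box that contains $Q$. The set $\Phi\doteq s(Q)$ is a contour of size $12L$, which we call the *frame*. It has four plaquettes in each of the $3L$ planes that meet $Q$.

Let $\mu_\Lambda^Q$ be the law of $\omega+Q$ under $\mu_\Lambda$. Inverting $Q$ changes the energy by at most $12L$, and so
$$
\mu^Q_\Lambda\le e^{12\beta L}\mu_\Lambda,\qquad\mu^Q\le e^{12\beta L}\mu. \tag{5.1}
$$

### 5.1. The stability of a cube

For a finite configuration $u$, call a plane *bad* if $u$ and $Q$ differ somewhere on it. Let $N(u)$ be the number of bad planes, counting all three directions.

**Lemma 5.1.** *If $N(u)\le L$, then $E(u)\ge12L+2N(u)$.*

*Proof.* A plane that is not bad has the same energy for $u$ as for $Q$. A bad plane that misses $Q$ has energy at least 4 rather than 0. It suffices to show that a bad plane $P$ that meets $Q$ has $E_P(u)\ge6$.

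Suppose not. By Lemma 3.1, $u\cap P$ is empty or is a rectangle different from the square $Q\cap P$. If it does not contain the square, it misses a whole row or column of the square. If it contains the square, it has an extra row or column.

In either case $u$ and $Q$ differ at $L$ sites of a line parallel to an axis. The $L$ planes normal to that line through these sites are bad. Together with $P$, this gives $N(u)>L$, a contradiction. ∎

To separate the droplet from the thermal background, define the *core* of a finite configuration $\omega$ by
$$
\widehat\omega\doteq\sum_{\gamma}u_\gamma,
$$
where the sum is over the contours of $\omega$ that intersect $\Phi$. We have
$$
N(\widehat\omega)\le N(\omega). \tag{5.2}
$$
Indeed, suppose $P$ is not bad for $\omega$. The frustrated plaquettes of $\omega$ in $P$ are then exactly those of $\Phi$. They are all retained in the core, and no others are added. By Lemma 3.1(a), $P$ is not bad for $\widehat\omega$.

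The metastable set is
$$
U\doteq\{\omega\subset\Lambda:N(\widehat\omega)<L\}.
$$
Write $s_x\doteq s(\{x\})$, which is a contour of size 12.

**Lemma 5.2.** *Suppose that $\omega\in U$ and $\omega^x\notin U$. Let $y$ be the sum of the $u_\gamma$ over the contours of $\omega$ that intersect $\Phi$ or are incompatible with $s_x$. Then $E(y)\ge14L-6$, and $\Phi\cup s(y)\cup s_x$ is connected.*

*Proof.* The contours of $\omega$ not included in $y$ are compatible with $s(y)\cup s_x$ and miss $\Phi$. They are therefore contours of $\omega^x$ that do not enter its core. Hence $\omega^x$ and $y^x$ have the same core. By (5.2),
$$
L\le N(y^x)\le N(y)+3.
$$

Write $y=\widehat\omega+y'$, so that $E(y)=E(\widehat\omega)+E(y')$. Lemma 3.1(b) gives $N(y)\le N(\widehat\omega)+E(y')/4$. By Lemma 5.1,
$$
E(y)\ge12L+2N(\widehat\omega)+E(y')\ge12L+2N(y)\ge14L-6.
$$

For the second claim, suppose that $s_x$ were compatible with $\Phi\cup s(\widehat\omega)$. Then $s(y'+\{x\})$, which is contained in $s(y')\cup s_x$, would miss $\Phi$ and be compatible with $s(\widehat\omega)$. The flip would not change the core, contrary to assumption. Thus $s_x$ is attached to the connected set $\Phi\cup s(\widehat\omega)$, and every contour of $y'$ is attached to $s_x$. ∎

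### 5.2. The probability of escape

We need one counting bound. For $k\ge4L$, there are at most $e^{24k}$ pairs $(x,y)$ with $y$ finite, $E(y)=k$ and $W=\Phi\cup s(y)\cup s_x$ connected.

To see this, note that $W$ contains a fixed plaquette and has size at most $k+12L+12\le4.25k$. There are at most $2\cdot100^{4.25k}$ choices for $W$, then $2^{4.25k}$ for $s(y)$, and then $17k$ for $x$. The same bound holds for the number of $y$ with $E(y)=k$ and $\Phi\cup s(y)$ connected.

By Lemma 3.3(a), the probability that all contours of a given $y$ are contours of $\omega$ is at most $e^{-\beta E(y)}$. Lemmas 5.1 and 5.2 therefore give
$$
\mu_\Lambda(U)\le2e^{-12(\beta-24)L}, \tag{5.3}
$$
$$
J\doteq\sum_{x\in\Lambda}\mu_\Lambda\big[c_x1_{\{\omega\in U,\ \omega^x\notin U\}}\big]\le Me^{-14(\beta-24)L}. \tag{5.4}
$$

Next we show that the droplet starts in $U$. Let $\omega$ have law $\mu_\Lambda$, and let $y$ be the sum of the $u_\gamma$ over its contours that are incompatible with $\Phi$. Then $\omega+Q$ and $y+Q$ have the same core. By (5.2) and Lemma 3.1(b), this core has at most $N(y+Q)\le E(y)/4$ bad planes. So $\omega+Q\notin U$ forces $E(y)\ge4L$, and
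$$
\mu^Q_\Lambda(U^c)\le2e^{-4(\beta-24)L}. \tag{5.5}
$$

Finally we control the contours outside the core. Let $H$ be the event that
$$
\sum_{\gamma\in\Gamma:\ \gamma\cap\Phi=\emptyset}|u_\gamma\cap Q|\ge L^3/10.
$$
Set $\lambda=6\beta/L^2$ and $a_\gamma=\lambda|u_\gamma\cap Q|$. Lemma 3.1(b) gives $|u_\gamma\cap Q|\le L^2|\gamma|/12$, so $a_\gamma\le\beta|\gamma|/2$.

Condition on the contours that intersect $\Phi$. By Lemma 3.3(a), the inequality $e^a-1\le ae^a$, and (3.2), the conditional expectation of $\exp\sum a_\gamma$ over the remaining contours is at most
$$
\exp\Big\{\sum_\gamma w_\gamma(e^{a_\gamma}-1)\Big\}
\le\exp\Big\{\lambda L^3\sum_{k\ge12}e^{(6-\beta/2)k}\Big\}\le e^{\lambda L^3/20}.
$$
The event $U$ is determined by the conditioning. Chebyshev's inequality thus yields
$$
\mu_\Lambda(U\cap H)\le\mu_\Lambda(U)\,e^{-3\beta L/10}. \tag{5.6}
$$

**Lemma 5.3.** *Let $X(0)$ have law $\mu^Q$, and let $t\le e^{(2\beta-337)L}$. With probability at least $1-Me^{-L}$, we have $m_Q(X(t))\le-5/7$ and at least $8L$ plaquettes of $\Phi$ are frustrated in $X(t)$.*

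*Proof.* The event is local, so it suffices to prove the bound in finite volume, uniformly in $\Lambda$.

In equilibrium, the expected number of jumps from $U$ to $U^c$ by time $t$ is $tJ$. By (5.1) and stationarity, the process started from $\mu_\Lambda^Q$ satisfies
$$
\mathbb P\big(X(t)\notin U\setminus H\big)\le\mu_\Lambda^Q(U^c)+e^{12\beta L}\big(tJ+\mu_\Lambda(U\cap H)\big).
$$
By (5.3)–(5.6), the right side is at most
$$
2e^{-4(\beta-24)L}+Mte^{-(2\beta-336)L}+2e^{(288-3\beta/10)L}\le Me^{-L}.
$$

Let $\omega\in U\setminus H$. A site where $\widehat\omega$ and $Q$ differ lies in three bad planes, one in each direction. There are at most $(L/3)^3$ such sites. Hence at most $L^3/27+L^3/10<L^3/7$ spins of $\omega$ in $Q$ are plus.

Moreover, more than $2L$ of the planes that meet $Q$ are not bad for $\widehat\omega$. Each contributes four frustrated plaquettes of $\Phi$. ∎

### 5.3. Completion of the proofs

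Let $F$ be an average of images of $f$ under translations and coordinate permutations. The triangle inequality gives $\operatorname{Var}_\mu(T_tF)\le C_f(2t)$. By (5.1), the density of $\mu^Q$ has squared $L^2(\mu)$ norm at most $e^{12\beta L}$. Therefore
$$
\big|\mu^Q(T_tF)-\mu(f)\big|^2\le e^{12\beta L}\,C_f(2t). \tag{5.7}
$$

*Proof of (3.6).* Take $F=m_Q$ when $f$ is a spin. When $f$ is a plaquette indicator, take $F$ to be the fraction of plaquettes of $\Phi$ that are frustrated. For large $t$ let
$$
L\doteq\Big\lceil\frac{\log t}{2\beta-337}\Big\rceil.
$$
By Lemma 5.3, the left side of (5.7) is at least $1/4$. Thus
$$
C_f(2t)\ge\tfrac14e^{-12\beta L}\ge M^{-1}t^{-12\beta/(2\beta-337)}.
$$
For $\beta\ge1000$ we have $12\beta/(2\beta-337)\le6+C_0/\beta$. Since $C_f$ is nonincreasing, the bound extends to all $t\ge1$. This completes the proof of Theorem 3.5. ∎

*Proof of Theorem 3.6.* Small $L$ are covered by increasing $M$. The first claim is contained in Lemma 5.3. For the second, combine (5.7) with (4.4). If $t\ge e^{(2\beta+337)L}$, the right side of (5.7) is at most
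$$
M\exp\big\{12\beta L-(2\beta+337)(6-420/\beta)L\big\}\le Me^{-2L}.\qquad∎
$$

*Proof of Corollary 3.7.* For (a), take $\Lambda=Q$. By (5.1), (5.3) and (5.5),
$$
\tfrac12e^{-12\beta L}\le\mu_\Lambda(U)\le\tfrac12.
$$
The test function $1_U$ shows that the gap is at most $2J/\mu_\Lambda(U)\le Me^{-(2\beta-336)L}$.

For (b), choose $L$ as in the proof of (3.6), increased if necessary to a fixed large value. By Lemma 5.3, there is $x\in Q$ for which
$$
Y\doteq\frac1t\int_0^t\sigma_x(X(s))\,ds
$$
has mean at most $-1/2$ under $\mu^Q$. Since $Y\ge-1$, it follows that $\mathbb P_{\mu^Q}(Y\le0)\ge1/2$. Now use (5.1) and the translation invariance of $\mu$. ∎

## 6. On mixing within the phase

The slow decay in Theorem 3.5 comes from the restriction to single spin updates. The dynamics that creates and erases whole contours has spectral gap at least $1/2$, by Lemma 3.3(b). We now measure the effect of this restriction on mixing.

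Let $\Lambda$ be a cube of side $n$. Let $t_{\mathrm w}(n)$ be the smallest $t$ such that
$$
\|\nu T_t^\Lambda-\mu_\Lambda\|_{\mathrm{TV}}\le1/8
$$
for every probability measure $\nu\le2\mu_\Lambda$. Such warm starts give little weight to the rare macroscopic droplets responsible for Corollary 3.7(a).

**Theorem 6.1.** *For all $n\ge1$,*
$$
M^{-1}n^{1/2-C_0/\beta}\le t_{\mathrm w}(n)\le Mn^{1/2+C_0/\beta}.
$$

*Proof.* It suffices to consider large $n$.

For the upper bound, let $\ell=\lceil\log(33n^3)/(\beta-6)\rceil$. By (3.2) and Lemma 3.3(a), a large contour is present with probability $\delta\le1/33$.

Let $h$ have mean zero and satisfy $|h|\le1$. On the event that there is no large contour, $|\Pi h|\le\delta/(1-\delta)$. Hence
$$
\|\Pi h\|_2^2\le\delta+\frac{\delta^2}{1-\delta}\le\frac1{32}.
$$
Apply this to $h=T_s^\Lambda g$ with $g=d\nu/d\mu_\Lambda-1$. As in Section 4.4, Lemma 4.2 gives
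$$
\|T_t^\Lambda g\|_2^2\le e^{-2t/K_\ell}+1/32.
$$
The total variation distance is at most $\frac12\|T_t^\Lambda g\|_2$. Therefore
$$
t_{\mathrm w}(n)\le2K_\ell\le Mn^{1/2+24/(\beta-6)}.
$$

For the lower bound, let
$$
L\doteq\Big\lfloor\frac{\log n}{4(\beta+2)}\Big\rfloor,\qquad m\doteq\big\lceil e^{12(\beta+1)L}\big\rceil.
$$
For large $n$ there are $m$ distinct translates of $Q$ inside $\Lambda$. Let $\Phi_i$ and $U_i$ be their frames and metastable sets. If $\Phi_i$ is a contour of $\omega$, then $\omega\in U_i$.

By Lemma 3.3(a), $\Phi_i$ is a contour with probability at least $1/m$, even given that $\Phi_1,\dots,\Phi_{i-1}$ are not. Thus $\mu_\Lambda(\bigcup_iU_i)\ge1-e^{-1}$. Each $U_i$ has probability at most $1/4$ by (5.3). Consequently some union $S$ of these sets satisfies $1/4\le\mu_\Lambda(S)\le1/2$.

By reversibility, the equilibrium rate of entry into $S$ equals the rate of exit. By (5.4), this rate is at most $Mme^{-14(\beta-24)L}$. The measure $\nu=\mu_\Lambda(\,\cdot\mid S^c)$ satisfies $\nu\le2\mu_\Lambda$, and so
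$$
\nu T^\Lambda_t(S)\le Mte^{-(2\beta-348)L}.
$$
At time $t_{\mathrm w}(n)$ the left side is at least $1/8$. This gives $t_{\mathrm w}(n)\ge M^{-1}n^{1/2-88/\beta}$. ∎

Three questions are not decided by these arguments. We have not shown that $-\log C_f(t)/\log t$ converges at fixed $\beta$, only that its limit points lie within $C_0/\beta$ of 6. We do not reach temperatures near the melting transition. Finally, our initial laws contain the thermal background. A start from an exact ground state, or from a perfect cube as in the simulations of [14, 15], has a density that is exponentially large in the volume, and (5.1) is then unavailable.

## Appendix

### A.1. Proof of Lemma 3.3

(a) Deleting $\gamma_1,\dots,\gamma_m$ is an injective map on the families that contain them, and it divides the weight by $\prod_jw_{\gamma_j}$. This proves the upper bound.

For the lower bound, let $\mathcal D'$ consist of the contours of $\mathcal D$ compatible with $\gamma$, and let $Z$ denote the partition function. Then $\pi_{\mathcal D}(\gamma\in\Gamma)=w_\gamma Z_{\mathcal D'}/Z_{\mathcal D}$. By (3.3),
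$$
Z_{\mathcal D}\le Z_{\mathcal D'}\prod_{\gamma'\nsim\gamma}(1+w_{\gamma'})\le Z_{\mathcal D'}e^{|\gamma|}.
$$

(b) Consider the process of [8]. Each contour present dies at rate 1. Each $\gamma\in\mathcal D$ is born at rate $w_\gamma$ when it is compatible with the current family. This process is reversible under $\pi_{\mathcal D}$, and its Dirichlet form is the sum in (b).

Run two copies with the same clocks, and let $\rho$ be the total size of the contours in their symmetric difference. Each such contour $\gamma$ dies at rate 1. A contour can be born in only one copy only if it is incompatible with some such $\gamma$. By (3.3), the drift of $\rho$ is at most $-\rho/2$.

The semigroup therefore contracts Lipschitz constants for $\rho$ by the factor $e^{-t/2}$. Applying this to a nonconstant eigenfunction shows that the spectral gap is at least $1/2$.

(c) We use induction on $|\mathcal D|$, in the manner of Dobrushin [7], to show that
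$$
\big|\pi_{\mathcal D}(F\mid\gamma\in\Gamma)-\pi_{\mathcal D}(F\mid\gamma\notin\Gamma)\big|\le b_\gamma. \tag{A.1}
$$
The second conditional law is $\pi_{\mathcal D\setminus\{\gamma\}}$, and $\pi_{\mathcal D}(\gamma\in\Gamma)\le w_\gamma$. Thus (A.1) implies
$$
|\pi_{\mathcal D}F-\pi_{\mathcal D\setminus\{\gamma\}}F|\le w_\gamma b_\gamma. \tag{A.2}
$$

With $\mathcal D'$ as in (a), the first conditional expectation in (A.1) is within $d_\gamma$ of $\pi_{\mathcal D'}F$. Pass from $\mathcal D\setminus\{\gamma\}$ to $\mathcal D'$ by deleting one contour at a time. By (A.2) for smaller collections, the expectation changes by at most $(\mathsf Ab)_\gamma$. Since $d+\mathsf Ab\le b$, this proves (A.1).

Now reveal the indicators in order. Given the past, the remaining contours have a law of the same form, and (A.1) applies to it. Hence
$$
\Delta_\gamma=(1_{\{\gamma\in\Gamma\}}-q)\,\theta,
$$
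where $q\le w_\gamma$ and $|\theta|\le b_\gamma$ are determined by the past. For $r\ge2$, the conditional $r$th absolute moment is at most $q\,b_\gamma^r$. ∎

### A.2. Proof of Lemma 3.4

Set $b_\gamma\doteq4|\gamma|e^{-\operatorname{dist}(u_\gamma,B)}$. Adding $\gamma$ changes $F$ by at most $b_\gamma/2$.

If $\gamma'\nsim\gamma$, then $u_\gamma$ and $u_{\gamma'}$ are within distance 1. By Lemma 3.2,
$$
\operatorname{dist}(u_\gamma,B)\le\operatorname{dist}(u_{\gamma'},B)+|\gamma'|.
$$
Thus $\mathsf Ab\le b/2$ by (3.3), and Lemma 3.3(c) applies.

For boxes $\Lambda\subset\Lambda'$, delete the contours with $u_\gamma\not\subset\Lambda$ one at a time. This gives
$$
|\mu_{\Lambda'}F-\mu_\Lambda F|\le\sum_{y\notin\Lambda}\ \sum_{\gamma:\,y\in u_\gamma}w_\gamma b_\gamma\le2\sum_{y\notin\Lambda}e^{-\operatorname{dist}(y,B)},
$$
where we used (3.3) and $\operatorname{dist}(y,B)\le\operatorname{dist}(u_\gamma,B)+|\gamma|$. The limit therefore exists and does not depend on the sequence of boxes. This yields its symmetries and the first bound in (3.4).

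Let $b'$ be the corresponding function for $G$. By orthogonality of martingale differences and Lemma 3.3(c),
$$
|\operatorname{Cov}_{\mu_\Lambda}(F,G)|\le\sum_\gamma w_\gamma b_\gamma b'_\gamma.
$$
Group the contours according to a site $y\in u_\gamma$ and use (3.3). Letting $\Lambda\uparrow\mathbb Z^3$ gives the second bound. ∎
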